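\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\uc}{u_{\mathrm c}}
\newcommand{\zc}{z_{\mathrm c}}
\newcommand{\xc}{x_{\mathrm c}}

\title{Interacting self-avoiding walks on the honeycomb lattice:\\ a proof of the collapse transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study interacting self-avoiding walks (ISAWs) on the honeycomb lattice, with weight $u$ per nearest-neighbour contact. Assuming that they collapse, Beaton, Guttmann and Jensen estimated the transition point to be $\uc=2.767\pm0.002$. We prove that they do collapse, at a positive and finite temperature.

For all large $u$ the free energy $\kappa(u)$ exists, the partition function is $\exp(n\kappa(u)-\Theta(\sqrt n\log u))$, and the size exponent is $\nu=\frac12$. The transition in the step fugacity is then first order. For $u\le1.006$ the free energy also exists, but there is no negative surface term. Thus $1.006\le\uc<\infty$. The numerical value of $\uc$ is not determined.
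\end{abstract}

\section{Introduction}

A self-avoiding walk (SAW) on the honeycomb lattice $\mathbb H$ is a lattice path $\omega=(\omega_0,\dots,\omega_n)$ that visits no vertex twice. We write $\Omega_n$ for the set of $n$-step SAWs from a fixed origin. Duminil-Copin and Smirnov \cite{DS12} proved that $|\Omega_n|^{1/n}\to\mu=\sqrt{2+\sqrt2}$.

\subsection{Interacting SAWs}

A \emph{contact} of $\omega$ is an edge that joins two of its vertices but is not one of its steps. With $c(\omega)$ the number of contacts, put
\[
c_n(u)=\sum_{\omega\in\Omega_n}u^{c(\omega)},\qquad
\kappa(u)=\limsup_{n\to\infty}\frac1n\log c_n(u).
\]
Let $\mathbb P_n$ be the law on $\Omega_n$ proportional to $u^{c(\omega)}$. Let $\langle R_{\mathrm g}^2\rangle_n$ be the mean-square radius of gyration under this law, expected to grow as $n^{2\nu}$.

The accepted picture has $\nu=\frac34$ for $u<\uc$, $\nu=\frac47$ at the $\theta$-point $\uc$ \cite{DS87}, and $\nu=\frac12$ for $u>\uc$. Owczarek, Prellberg and Brak \cite{OPB} proposed that for $u>\uc$ the partition function also carries a surface factor $e^{-\mathrm{const}\sqrt n}$; see \cite{BOS} for numerical evidence. Working within this picture, Beaton, Guttmann and Jensen \cite{BGJ} obtained $\uc=2.767\pm0.002$ on $\mathbb H$ from 75-step series. They noted that even the existence of the limit $\kappa(u)$ had been proved only for $u\le1$.

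Collapse has been proved for partially directed walks \cite{BGW,NP}, recently also in three dimensions \cite{dHP}, and for prudent walks by P\'etr\'elis and Torri \cite{PT}, who list the unrestricted case as an open problem. For unrestricted walks on $\mathbb Z^d$, Ueltschi \cite{Ue} treated weak attraction with infinite-range steps. Hammond and Helmuth \cite{HH} treated a weak attraction between parallel edges. We know of no published proof of collapse for the nearest-neighbour ISAW.

\subsection{The collapse transition}

We call $u$ \emph{collapsed} if $c_n(u)\le e^{n\kappa(u)-a\sqrt n}$ for some $a>0$ and all large $n$. We define $\uc$ as the infimum of the collapsed values. Our two theorems give $1.006\le\uc<\infty$.

\begin{theorem}\label{weak}
There is a constant $C$ such that $c_n(u)\ge C^{-1}e^{n\kappa(u)}$ for all $n$ and all $0<u\le1.006$. In particular $\kappa(u)$ is a limit, and $u$ is not collapsed.
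\end{theorem}

\begin{theorem}\label{strong}
There are constants $0<a<A$ and $u_0$ such that the following hold for $u\ge u_0$ and $n\ge n_0(u)$.
\begin{enumerate}
\item[(i)] $u^{-A\sqrt n}\le c_n(u)e^{-n\kappa(u)}\le u^{-a\sqrt n}$. In particular $\kappa(u)$ is a limit, and $u$ is collapsed.
\item[(ii)] $\mathbb P_n(\operatorname{diam}\omega\ge y)\le u^{-ay}$ for all $y\ge A\sqrt n$, and $an\le\langle R_{\mathrm g}^2\rangle_n\le A^2n$.
\item[(iii)] Give the polygons in a large triangle weight $z$ per step and $u$ per contact. Their limiting free energy per lattice vertex vanishes exactly for $z\le e^{-\kappa(u)}$. At that point the density jumps from $0$ to a value that tends to $1$ as $u\to\infty$.
\end{enumerate}
Moreover $\kappa(u)-\frac12\log u\to h_0>0$ as $u\to\infty$, where $h_0$ is the entropy per vertex of fully packed configurations without cycles.
\end{theorem}

The Bethe ansatz predicts $e^{h_0}=3^{3/4}/2$ \cite{BSY}. We use only $h_0>0$, which is proved below.

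\subsection{Honeycomb ISAWs and fully packed loops}

The proof of Theorem \ref{strong} is a Peierls argument. We fill the empty space around a globule with a sample of the dense phase and show that this gains weight in proportion to the perimeter. Filling holes with polygons was used for non-interacting walks by Duminil-Copin, Kozma and Yadin \cite{DKY}. The comparison of pressures is in the spirit of Pirogov--Sinai theory.

The honeycomb lattice presents a particular obstacle. The contacts of a fully packed configuration form a perfect matching, and so define a height function \cite{BN}. Two dense regions with different slopes cannot be joined without vacancies. For a straight zigzag boundary, the vacancies in our construction cost just as much energy as the boundary they replace. We therefore need the exact leading cost of a join, and in this case the gain comes from entropy: such a boundary freezes the configuration behind it.

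\subsection{Outline of the paper}

Section \ref{sec:surgery} develops the operations on configurations and two entropy bounds. Theorem \ref{weak} is proved in Section \ref{ssec:weak}. Section \ref{ssec:domain} contains the main estimate, which is applied to polygons in Section \ref{ssec:poly} and to walks in Section \ref{ssec:walks}. Theorem \ref{strong} is deduced in Section \ref{ssec:end}, and Section \ref{sec:conc} lists what remains open.

\section{Lattice surgery}\label{sec:surgery}

\subsection{Configurations and pressure}

The faces of $\mathbb H$ are the sites of a triangular lattice $\mathbb T$, which we scale to have unit edges. The vertices of $\mathbb H$ are the unit triangles of $\mathbb T$. A \emph{line} is a lattice line of $\mathbb T$; one of the three directions is horizontal. A \emph{row} is the zigzag path of $\mathbb H$ between two consecutive parallel lines. Every edge of $\mathbb H$ lies in exactly two rows. We write $\Lambda_N$ for a triangle of side $N$, which contains $N^2$ vertices.

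For a vertex set $B$, let $\partial B$ be the set of edges with exactly one end in $B$. If $B$ is finite and connected, the edges from $B$ to one component of $B^c$ are dual to a circuit of $\mathbb T$. We call this circuit a \emph{contour} of $B$.

Colour the faces $+$ or $-$, and call an edge \emph{occupied} if it separates opposite colours. The set of occupied edges is a \emph{configuration}. Each vertex meets two occupied edges or none, and is accordingly \emph{occupied} or \emph{vacant}. A finite configuration is a union of disjoint cycles, and is a \emph{polygon} if there is only one. To \emph{flip} a face is to change its colour. A path \emph{touches} a face if it contains one of its vertices. A \emph{pattern} on $B$ records which edges of a configuration are occupied at each vertex of $B$.

A \emph{boundary edge} joins an occupied vertex to a vacant one. Write $|\xi|$ for the number of occupied vertices of $\xi$, $b(\xi)$ for the number of boundary edges, and $b_B(\xi)$ for the number of those with both ends in $B$. Put
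\[
w(\xi)=x^{|\xi|}e^{-\beta b(\xi)},\qquad
w_B(\zeta)=x^{|\zeta|}e^{-\beta b_B(\zeta)},\qquad
u=e^{2\beta},\quad x=z\sqrt u .
\]
We use the same weight for walks. Counting the edges at occupied vertices gives, for a polygon $P$ and for $\omega\in\Omega_n$,
\begin{equation}\label{weights}
w(P)=z^{|P|}u^{c(P)},\qquad w(\omega)=x^{n+1}e^{-\beta(n+3)}u^{c(\omega)}.
\end{equation}

The configurations without cycles form a compact, translation-invariant set. For an invariant probability measure $\lambda$ on this set, let $h(\lambda)$, $\rho(\lambda)$ and $b(\lambda)$ be the entropy, the number of occupied vertices and the number of boundary edges, each per vertex. The \emph{pressure} is
\[
\psi(x)=\max_\lambda\,\{h(\lambda)+\rho(\lambda)\log x-\beta b(\lambda)\},
\]
and a maximiser is an \emph{equilibrium state}. Let $h_0$ be the largest entropy among measures with $\rho=1$. Then $\psi\ge\psi_0:=\max(0,h_0+\log x)$. We use three standard facts \cite{Ru}.

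\begin{description}
\item[(P1)] The maximum is attained, and a limit of equilibrium states at $x_i\to x$ is an equilibrium state at $x$. This follows from upper semicontinuity of $h$.
\item[(P2)] The patterns on $\Lambda_N$ with at most one cycle have total weight at most $e^{\psi N^2+o(N^2)}$. Those with no cycle and no vacancy number at most $e^{h_0N^2+o(N^2)}$. This follows by averaging the finite-volume Boltzmann measure over translations.
\item[(P3)] Let $\lambda$ be an equilibrium state that is invariant under rotation by $2\pi/3$; this can be arranged by averaging. For a finite set $F$ and any function $f$, summing over the patterns in the support of $\lambda$,
\[
\sum_\varphi w_F(\varphi)e^{-f(\varphi)}\ge\exp\big(\psi|F|-C|\partial F|-\mathbb E_\lambda f\big).
\]
This is Jensen's inequality together with the chain-rule bound $h(\lambda)|F|-C|\partial F|$ for the entropy on $F$.
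\end{description}

Throughout, $C$ denotes an absolute constant and $C_k$ a constant depending on $k$. The symbols $O(N)$ and $o(N^2)$ refer to $N\to\infty$ with everything else fixed. The symbols $o(1)$ and $o(\beta)$ refer to $\beta\to\infty$ with the auxiliary constants fixed. They are uniform in $x\in[\frac12,1]$ and in the sets and patterns involved.

\subsection{Merging cycles}

A \emph{net} is a finite set $\cN$ of faces whose connected components are more than $10$ apart. Let $\cN^+$ consist of $\cN$ and the neighbouring faces. Link a cycle to a component of $\cN$ if it touches a face in or next to that component. We say that $\cN$ \emph{ties} a finite configuration if the resulting bipartite graph is connected.

\begin{lemma}\label{merge}
Suppose that $\cN$ ties a configuration with $Y$ cycles, and that $J$ faces of $\cN$ are untouched. Then the configuration can be turned into a polygon by at most $C(Y+J)$ flips, all within distance $2$ of $\cN$. The polygon touches each face of $\cN$ or one of its neighbours.
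\end{lemma}

\begin{proof}
If $Y=0$, first flip one face of $\cN$. We then use two moves.

\emph{Merging.} Suppose that $g\in\cN^+$ is touched by more than one cycle. The configuration meets $g$ in two or three arcs. If these all belong to different cycles, flipping $g$ merges those cycles.

Otherwise $g$ has vertices $v_1,\dots,v_6$, with $v_1v_2$ on one cycle and $v_3v_4$, $v_5v_6$ on another. The face $g'$ across $v_2v_3$ is touched by both. If $g'$ has two arcs, flip it. If $g'$ has three arcs, flip $g$ instead. By planarity this leaves two cycles, one through $v_3$ and the other through $v_4$. Consider the face $g''$ across $v_3v_4$, and let $v_3y$ be its common edge with $g'$. The edges of $g'$ are alternately occupied, so the second occupied edge at $y$ lies on $g''$. Hence $g''$ has an arc with at least two edges, and so has exactly two arcs. Flip $g''$.

In every case the number of cycles falls and the merged cycle touches $g$. So $\cN$ still ties the configuration, and $J$ grows by at most $C$.

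\emph{Growing.} Suppose that no face of $\cN^+$ is touched by two cycles. Let $g_1\in\cN$ be a face not touched by a cycle $P$, and suppose that some but not all of its neighbours are touched by $P$. Choose adjacent neighbours $g,g'$ of $g_1$ such that $P$ touches $g$ but not $g'$. Three consecutive vertices of $g$ are off $P$, so $g$ has a single arc, with one or two edges. Flipping $g$ reroutes $P$ and vacates at most one vertex. Afterwards $P$ touches $g_1$, and still touches every face that it touched before.

Suppose that several cycles remain and no merge is available. Some component of $\cN$ is linked to two cycles. Take a shortest path of faces $g_0,\dots,g_d$ that meets this component, has its interior in the component, and has ends touched by different cycles. If $d\ge2$, the interior faces are untouched, and growing at $g_1$ lowers $J$. If $d=1$, we may assume $g_1\in\cN$. Some neighbour of $g_1$ is touched by the same cycle as $g_1$, so the cycle at $g_0$ can be grown at $g_1$. A merge is then available. Thus one cycle remains after $C(Y+J)$ flips.

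Finally, continue growing for as long as possible. Every untouched face of $\cN$ with a touched neighbour then has only touched neighbours. Each component of $\cN$ is connected and linked to the polygon, so the last assertion follows.
\end{proof}

Each flip changes the weight by a factor between $e^{-C\beta}$ and $e^{C\beta}$ when $x\in[\frac12,1]$ and $\beta\ge1$. Since the flips are close to $\cN$, a given polygon arises from at most $C^{|\cN|}$ configurations.

As a first application, take a pattern on $\Lambda_N$ without cycles, colour all outside faces $+$, and let $\cN$ be the boundary of $\Lambda_N$. Lemma \ref{merge} \emph{closes} the pattern into a polygon in $\Lambda_{N+C}$ by changing at most $CN$ vertices, all near the boundary. With (P2) and (P3) this gives, for all $x,\beta>0$,
\begin{equation}\label{polypressure}
\psi=\lim_{N\to\infty}N^{-2}\log\sum_{P\subset\Lambda_N}w(P).
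\end{equation}

\subsection{Updating rules for a row}

We build configurations one row at a time and keep track of which strand ends are connected, as in the transfer-matrix method used in \cite{BGJ}.

Suppose that the faces at positions $i\in\mathbb Z$ of a horizontal line have colours $a_i$. Its \emph{word} has $s_i=1$ if $a_i\ne a_{i+1}$, and $s_i=0$ otherwise. Thus a $1$ is a strand crossing the line. Number the $1$s consecutively from left to right. The row above the line is $\dots,d_i,e_i,d_{i+1},\dots$, where $d_i$ has a downward edge, with letter $s_i$, and $e_i$ has an upward edge.

\begin{description}
\item[Right step.] Give the face at $i+\frac12$ on the next line the colour $-a_i$. The word is reproduced, shifted to the right by $\frac12$. Every edge $e_{i-1}d_i$ is occupied, and $d_ie_i$ is occupied exactly when $s_i=0$. So there are no vacancies, and the strand that enters at the $t$-th $1$ leaves at the $(t-1)$-th.
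\end{description}
Flipping the new face at $i+\frac12$ switches the edges $e_{i-1}d_i$ and $d_ie_i$, and the upward edges at $e_{i-1}$ and $e_i$. We do this only when $s_{i-1}=0$, and there are two cases.
\begin{description}
\item[Jump, $01\to10$.] Let $s_i$ be the $t$-th $1$. The incoming strands $t$ and $t+1$ are now joined to each other, as are the outgoing strands $t-1$ and $t$. There are still no vacancies.
\item[Creation, $00\to11$.] The vertex $d_i$ becomes vacant, and two outgoing strands are joined to each other. No two incoming strands are joined, so no cycle is closed.
\end{description}
Several such flips can be made in one step, at non-adjacent faces. A \emph{left step} is the mirror image of a right step, and its jumps are $10\to01$.

\begin{lemma}\label{wait}
Suppose that jumps are requested at finitely many $1$s, whose numbers differ pairwise by at least $3$. However the incoming strands are already connected, the jumps can be made in two right steps without closing a cycle. The same holds for left steps.
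\end{lemma}

\begin{proof}
In the first step, take the requests in turn and make each jump unless it would close a cycle. If the jump at $t$ is postponed, the strands $t$ and $t+1$ are the two ends of one path. After the first step these ends have numbers $t-1$ and $t$. Make all postponed jumps in the second step. The jump at $t$ joins $t$ to $t+1$, and no jump involves $t-1$. The path therefore keeps a free end and is not part of a cycle.
\end{proof}

This shows that $h_0>0$. Repeat the word $01011$ periodically, and group the rows into fours, with two right steps followed by two left steps. In each group, each period may be left alone or may have its first $1$ jump and then jump back. By Lemma \ref{wait}, these choices give at least $2^{N^2/C}$ patterns on $\Lambda_N$ with no cycle and no vacancy, for large $N$. Now apply (P2).

\subsection{Joining two configurations}

Fix $k\ge5$ and put $D=10k^2+8$. Let $Q$ be a rectangle of height $D$ rows, whose base lies on a line and is divided into $m$ \emph{windows} of length $k$. Given a configuration, consider the $k$ edges that cross the base in window $j$. Let $S_j$ be the number that are occupied, and $V_j$ the number whose end outside $Q$ is vacant. Define $S'_j$ and $V'_j$ in the same way on the top of $Q$, and put
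\[
\phi_j=\tfrac32|S_j-S'_j|+V_j+V'_j-\big(\min(V_j,S'_j)-S_j\big)_+ .
\]

\begin{lemma}\label{join}
In any finite configuration $\xi$, the faces of $Q$ can be recoloured so that:
\begin{enumerate}
\item[(i)] at most $\sum_j\phi_j+Cm+C_k$ boundary edges have an end in $Q$, and at most $Cm+C_k$ vertices outside $Q$ are changed;
\item[(ii)] at most $C_k$ faces of $Q$ are untouched;
\item[(iii)] all but $Cm+C_k$ of the cycles are cycles of $\xi$ that avoid $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the base and on the top, recolour the first four faces of each window $+,+,-,+$. This changes at most $C$ vertices per window. Extend both lines beyond $Q$ by further windows with word $0110\cdots0$. Every window now begins with the \emph{marker} $011$, and $S_j$ and $S'_j$ are even.

We colour the whole strip between these two lines and use the result only in $Q$. The two vertical sides of $Q$ contribute at most $C_k$ to each count. Other paths outside $Q$ connect some of the strand ends on the base and top in pairs, and we regard these connections as already present.

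\emph{The lower part.} In each window with $S_j<S'_j$ we make $(S'_j-S_j)/2$ creations. The markers are left unchanged.

In the first right step, make as many of these creations as possible directly above vacant vertices. Position $i$ is available if the vertex below $d_i$ is vacant and $s_{i-1}=0$. There are at least $V_j-S_j-C$ such positions, and we may use all those of one parity. Hence the number $G_j$ of these creations satisfies
\begin{equation}\label{cheap}
2G_j\ge\big(\min(V_j,S'_j)-S_j\big)_+-C .
\end{equation}

Next, in every window, use jumps to move the $1$s after the marker to the left of the $0$s. At most $k^2$ jumps are needed per window. Jumping $1$s in different windows are separated by the two $1$s of a marker. So by Lemma \ref{wait}, $2k^2$ right steps suffice and no cycle is closed. Make the remaining creations in one more right step, on the leftmost $0$s after the marker. Then take $2k^2+2$ left steps without flips, to cancel the shift. Window $j$ now reads $011\,1\cdots1\,0\cdots0$, with $\max(S_j,S'_j)$ ones, and its first face is $+$.

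\emph{The upper part.} Work downwards from the top in the same way, again without closing a cycle. We arrive at the same line of colours.

\emph{The middle part.} Between these two equal lines insert $k$ blocks, each made of $k$ right steps followed by $k$ left steps. Without flips, each strand passes through to the same position. Label it by its number at the bottom of the middle part.

Let $t$ be the number of the first $1$ of a window. A jump of this $1$ in the $i$-th right step of a block reconnects the strands labelled $t+i-1$ and $t+i$. That is, it cuts both strands, joins the lower ends, and joins the upper ends. Jumping back in the $i'$-th left step reconnects the strands labelled $t+k-i'$ and $t+k-i'+1$. So in each block, each window can reconnect any two pairs of neighbouring strands of that window and restore its word.

If we reconnect two different components, at least one of which is a cycle, they merge into one. Under such operations each labelled strand remains within a single component. If the strands of a window belong to three or more cycles, we can make two such reconnections in succession, using one block. Reconnections made for other windows never increase this number of cycles. So $k$ blocks suffice to leave at most two cycles per window. Every cycle formed in the strip passes through the middle part, and (iii) follows.

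The only vacancies in the strip are the $\frac12\sum_j|S_j-S'_j|$ creations. No two are adjacent in a row, which gives (ii). Each contributes at most three boundary edges, and each vacant vertex just outside the base or top contributes at most one. A creation directly above a vacant vertex reduces their joint contribution from four to two. With \eqref{cheap} this gives (i).
\end{proof}

We shall apply the lemma to several rectangles in succession. By (iii), each application increases by at most $Cm+C_k$ the number of cycles that avoid all untreated rectangles.

We also need the mean of $\phi_j$ when the configuration above $Q$ is random. Suppose that its law is invariant under translations and under rotation by $2\pi/3$, and has density $\rho\ge1-\eta$. Each edge is then occupied with probability $\frac23\rho$, so $\mathbb ES'_j=\frac23\rho k$ and $\mathbb EV'_j\le\eta k$. The inequalities $\min(y,y')\ge yy'/k$ on $[0,k]^2$ and $y_+\ge y/4$ give
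\[
\phi_j\le\tfrac32\big(S_j+S'_j-2S_jS'_j/k\big)+V_j+V'_j-\tfrac14\big(V_jS'_j/k-S_j\big).
\]
Therefore
\begin{equation}\label{meancost}
\mathbb E\phi_j\le k+\tfrac56V_j-\tfrac14S_j+C\eta k .
\end{equation}

\subsection{Entropy bounds}

From now on $\beta$ is large, $x\in[\frac12,1]$ and $r=\lceil\beta\rceil$. Let $T$ be a triangle of side $r$, with one side chosen as its base. For a pattern $\zeta$ on $T$, let $\Delta_T(\zeta)$ be the sum of three terms: $b_T(\zeta)$, the number of occupied edges crossing the base, and the number of edges crossing the base whose end in $T$ is vacant.

\begin{lemma}\label{entropy}
There is an absolute constant $\delta_0>0$ such that, for any finite set $B$, and summing over patterns with at most one cycle,
\begin{align}
\sum_{\zeta\text{ on }B}x^{|\zeta|}e^{-\beta b_B(\zeta)/24}&\le\exp\big((\psi_0+o(1))|B|+o(\beta)|\partial B|\big),\label{enta}\\
\sum_{\zeta\text{ on }T}x^{|\zeta|}e^{-\beta\Delta_T(\zeta)/12}&\le\exp\big((\psi_0-\delta_0)r^2\big).\label{entb}
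\end{align}
\end{lemma}

\begin{proof}
Tile the plane by triangles of side $q=\lfloor\beta^{1/4}\rfloor$. A pattern on a tile is empty, has no vacancy, or contains a boundary edge. By (P2), a tile inside $B$ that contains no cycle contributes at most
\[
1+x^{q^2}e^{(h_0+o(1))q^2}+4^{q^2}e^{-\beta/24}\le e^{(\psi_0+o(1))q^2}.
\]
At most $|\partial B|$ tiles lie partly in $B$, and each contributes at most $4^{q^2}=e^{o(\beta)}$. Allowing one tile to contain a cycle costs a factor $1+|B|4^{q^2}$, which is absorbed since $|B|\le|\partial B|^2$. This proves \eqref{enta}.

For \eqref{entb}, fix a small $\theta>0$. By \eqref{enta}, the patterns with $\Delta_T\ge\theta r$ contribute at most $\exp((\psi_0-\theta/24+o(1))r^2)$.

Now suppose $\Delta_T<\theta r$, and draw $T$ with its base at the bottom. Consider the rows of $T$ in one non-horizontal direction. A row that contains a vacancy either starts with a vacancy at the base or contains a boundary edge. So there are at most $2\theta r^2$ vacancies.

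Each horizontal row of $T$ has the form $d\,e\,d\cdots e\,d$. Sum the degrees over a maximal interval of occupied vertices in it. The number of occupied upward edges minus the number of occupied downward edges is the sum of two contributions, one from each end of the interval. An end of type $e$ contributes $1$, and it is followed by a boundary edge of the row. An end of type $d$ contributes $-1$, or $0$ if a strand leaves $T$ there. By induction on the height, every horizontal line in $T$ is crossed by at most $\Delta_T<\theta r$ strands.

The pattern is determined by its vacancies, its occupied vertical edges and the first edge of each horizontal row. So there are at most $\exp(C\theta\log(1/\theta)r^2+Cr)$ such patterns. Each has $x^{|\zeta|}\le4^{\theta r^2}e^{(\psi_0-h_0)r^2}$. Since $h_0>0$, a small absolute $\theta$ gives \eqref{entb}.
\end{proof}

Apply \eqref{enta} to $\Lambda_N$, use Jensen's inequality and let $N\to\infty$. For every invariant $\lambda$ this gives $h(\lambda)+\rho(\lambda)\log x-\beta b(\lambda)/24\le\psi_0+o(1)$. Consequently
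\begin{equation}\label{apriori}
\psi=\psi_0+o(1),\qquad\text{and}\qquad\beta\,b(\lambda)=o(1)\ \text{ for every equilibrium state }\lambda .
\end{equation}

\section{Results}

\subsection{Weakly attracting walks}\label{ssec:weak}

The following argument adapts to $\mathbb H$ the idea of repulsion on average, due to Ueltschi \cite{Ue} and to Hammond and Helmuth \cite{HH}.

\begin{proof}[Proof of Theorem \ref{weak}]
For $u\le1$ the sequence $c_n(u)$ is submultiplicative, and the result follows. Let $1<u\le1.006$ and $\zc=e^{-\kappa(u)}$. Since $c(\omega)\le(n+3)/2$, we have $\mu^{-1}u^{-1/2}\le\zc\le\mu^{-1}$. Thus $\zc^4>0.084$, while $u^{12}<1.075$. For $z$ slightly larger than $\zc$ we therefore have
\[
u^{12}\le1+z^4,\qquad z^2u\le1 .
\]

Work on a large torus whose faces are properly coloured with three classes. The faces of one class partition the vertices. Weight each walk by $z$ per step and $u$ per contact, and let $\chi<\infty$ be the total weight of the walks from a fixed vertex.

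Split a walk into its first $n$ steps $\omega^1$ and the remainder $\omega^2$. Let $j$ be the number of contacts between the two parts that belong to neither part alone. Discard the at most nine faces that contain an endpoint of either part. Call a remaining face \emph{good} if it is touched by $\omega^1$ and meets $\omega^2$ in exactly one arc. We claim that the number $G$ of good faces satisfies $j\le4G+C$.

Join two faces when their common edge is one of the $j$ contacts. Each face has at most two such edges, so the resulting graph is a union of paths and cycles. A face with such an edge that is not good has two arcs of $\omega^2$ and a single edge of $\omega^1$. That edge has one of the $j$ contacts at each end, and at both ends $\omega^1$ continues around the face on its other side. So $t$ consecutive faces that are not good force $\omega^1$ to use $t+2$ consecutive edges of one hexagon. Hence $t\le3$. Paths end in good faces, except next to discarded faces, and the claim follows.

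Some class contains at least $G/3$ good faces. In any subset of these, replace the arc of $\omega^2$ by the complementary arc. The result is self-avoiding. Replacing an arc of $i\le3$ edges adds $6-2i$ steps and destroys at most $i-1$ contacts of $\omega^2$, so it multiplies the weight by at least $z^4$. The modified walk meets $\omega^1$, apart from at its starting point, precisely on the chosen faces. So $\omega^2$ can be recovered from the modified walk, $\omega^1$ and the class.

Since $u^j\le C(1+z^4)^{G/3}$, the total weight of the continuations of $\omega^1$, including the factor $u^j$, is at most $C\chi$. On a torus that is large compared with $n$ we obtain
\[
\chi\le\sum_{i<n}c_i(u)z^i+Cc_n(u)z^n\chi .
\]
Suppose $Cc_n(u)\zc^n<1$ for some $n$. Then for some $z>\zc$, $\chi$ is bounded uniformly in the size of the torus. So $\sum_ic_i(u)z^i$ converges, which contradicts the definition of $\zc$.
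\end{proof}

\subsection{The partition function of a domain}\label{ssec:domain}

Let $B$ be a finite connected set with $n(B)$ contours. Let $\cP(B)$ be the set of patterns on $B$ obtained by restricting polygons that pass within distance $r$ of every contour of $B$. Let $b_B^+(\zeta)$ be the number of boundary edges when all vertices outside $B$ are regarded as occupied. Given an integer $M$, put
\[
K=Mr,\qquad \ell(B)=|\partial B|+Kn(B).
\]
Given $\eta>0$, we call $x$ \emph{liquid} if some equilibrium state at $x$ has $\rho\ge1-\eta$.

\begin{proposition}\label{domain}
There are absolute constants $M$ and $\eta,\delta\in(0,\frac14)$ such that, for all large $\beta$, all liquid $x\in[\frac12,1]$ and all finite connected $B$,
\[
\sum_{\zeta\in\cP(B)}x^{|\zeta|}e^{-\beta b_B^+(\zeta)}\le\exp\big(\psi|B|+(1-\delta)\beta\,\ell(B)\big).
\]
\end{proposition}

A polygon that fills $B$ pays $\beta$ for each edge of $\partial B$. The factor $1-\delta$ will leave part of that cost as surface tension.

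\begin{proof}
Write $\ell=\ell(B)$. We shall fix $M$ and $k$ large, then $\eta$ small, and finally take $\beta$ large.

\emph{Step 1: straightening the boundary.} Tile the plane by triangles of side $r$, called \emph{cells}. Cut the contours of $B$ into at most $\ell/K$ arcs, each with at most $K$ edges. The \emph{hull} of an arc is the smallest convex union of cells that contains its $2r$-neighbourhood. Let $H$ be the union of the hulls. It contains at most $CM\ell/r$ cells.

The \emph{core} $R=B\setminus H$ is a union of cells. A cell of $H$ that shares a side with $R$ is a \emph{border cell}. It lies in $B$, since otherwise the adjacent cell of $R$ would be within distance $2r$ of a contour.

Put $p=|\partial R|$, and let $\alpha$ be the restriction of $\zeta$ to $R$. Let $S=S(\alpha)$ count the occupied edges of $\partial R$, and let $V=V(\alpha)$ count the edges of $\partial R$ whose end in $R$ is vacant. Put $E=b_B^+(\zeta)-b_R(\alpha)$. We claim that
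\begin{equation}\label{crofton}
p\le\ell+C\ell/M,\qquad V\le E+C\ell/M .
\end{equation}

From each edge of $\partial R$, follow each of its two rows away from $R$, stopping on reaching $B^c$ or $R$. If we return to $R$, we have crossed a whole hull along a row that its arc does not cross. An arc is connected, so it crosses all but $Cr$ of the rows that meet its hull. Hence at most $Cr\ell/K=C\ell/M$ of the $2p$ paths return to $R$.

Each other path ends with an edge of $\partial B$. If it starts at a vacant vertex, it also contains an edge counted by $E$, because $B^c$ is regarded as occupied. Within one row these paths are edge-disjoint, and every edge lies in two rows. This proves \eqref{crofton}.

\emph{Step 2: the sum outside the core.} By \eqref{crofton},
\[
E\ge\tfrac56V-\tfrac14S+\tfrac1{12}(E+V+S)-C\ell/M .
\]
Give each border cell a base on $\partial R$. Let $B_0$ be the part of $B\setminus R$ outside the border cells. Then
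\[
E+V+S\ge b_{B_0}(\zeta)+\sum_{T\text{ border}}\Delta_T(\zeta).
\]
There are at least $p/(3r)$ border cells. Also $|B_0|\le CMr\ell$ and $|\partial B_0|\le C\ell$. Apply \eqref{entb} to each border cell and \eqref{enta} to $B_0$. For some absolute $\delta_1\in(0,\frac12)$ and every $\alpha$, we get
\begin{equation}\label{step2}
\sum_{\zeta:\ \zeta|_R=\alpha}x^{|\zeta|-|\alpha|}e^{-\beta E}
\le\exp\Big(\psi|B\setminus R|-\beta\big(\tfrac56V-\tfrac14S\big)-\delta_1\beta p+\beta\ell\big(C/M+o(1)\big)\Big).
\end{equation}

\emph{Step 3: the sum over the core.} We show that, summing over restrictions $\alpha$ of patterns in $\cP(B)$,
\begin{equation}\label{step3}
\sum_\alpha w_R(\alpha)\,e^{-\beta(p+\frac56V-\frac14S)}
\le\exp\Big(\psi|R|+\beta\ell\big(C/k+CM\eta+o(1)\big)\Big).
\end{equation}

Let $\lambda$ be a rotation-invariant equilibrium state with $\rho\ge1-\eta$. Let $N$ be a large multiple of $r$. Place in $\Lambda_N$ a periodic array of $t$ translates of $B\cup H$, using translations that preserve the cells. Take the period at most $C\ell$, and leave gaps of at least $r$ between the copies and at the boundary of $\Lambda_N$. Then $t/N^2$ stays bounded away from $0$ as $N\to\infty$.

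Put patterns $\alpha_1,\dots,\alpha_t$ on the copies of $R$. On the remaining part $F$ of $\Lambda_N$, put a pattern $\varphi$ sampled from $\lambda$. For each pattern fix a colouring that produces it. Faces in or on the boundary of a copy of $R$ take their colours from the $\alpha_i$, the other faces of $\Lambda_N$ take theirs from $\varphi$, and all faces outside are $+$.

On every cell side in the boundary of a copy of $R$, erect a rectangle of height $D$ inside the border cell. Its base covers the side except for a length of at most $C_k$ at each end, which keeps the rectangles disjoint and inside their cells. Apply Lemma \ref{join} to the rectangles in turn.

The resulting configuration differs from the $\alpha_i$ and $\varphi$ in the rectangles, at $Ctp/k+C_ktp/r$ further vertices, and at $O(N)$ vertices near the boundary of $\Lambda_N$. Neither $\varphi$ nor any $\alpha_i$ contains a cycle. So there are at most $Ctp/k+C_ktp/r+O(N)$ cycles.

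Let $\cN$ consist of the faces in the rectangles and the faces on
\begin{itemize}
\item the sides of all cells in the copies of $H$,
\item the boundary of $\Lambda_N$,
\item paths along cell sides, of total length $Ct\ell+O(N)$, that run outside the copies of $B$ and connect their outermost hulls to one another and to the boundary of $\Lambda_N$.
\end{itemize}
Its components are at least $r/2$ apart, and every cycle touches it. The hulls along any one contour contribute a connected part of $\cN$. The polygon from which $\alpha_i$ came enters the hulls along every contour. It can pass from one component of $\cN$ to another only along a path in $R$, and such a path is still present away from $\cN$. Hence $\cN$ ties the configuration.

The faces in the rectangles are touched, with $C_k$ exceptions per rectangle. Any other face of $\cN$ is within distance $C_k$ of a corner of a cell, or is near the boundary of $\Lambda_N$, or is untouched with probability at most $\eta$. So the mean number of untouched faces in $\cN$ is at most $t\ell(CM\eta+o(1))+O(N)$.

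Lemma \ref{merge} now produces a polygon $P\subset\Lambda_{N+C}$. By Lemma \ref{join}(i) and \eqref{meancost},
\[
w(P)\ge w_F(\varphi)\,e^{-\beta f}\prod_iw_R(\alpha_i),
\]
where $f$ is a function of $\varphi$ and the $\alpha_i$ with
\[
\mathbb E_\lambda f\le\sum_i\big(p+\tfrac56V(\alpha_i)-\tfrac14S(\alpha_i)\big)+t\ell\big(C/k+CM\eta+o(1)\big)+O(N).
\]
The powers of $x$ from the rectangles have been absorbed in the $o(1)$ term, since the rectangles contain at most $C_ktp$ vertices.

All changes were made near $\cN$. So each $P$ arises at most $C^{|\cN|}=e^{o(\beta)t\ell+O(N)}$ times. Sum over $\varphi$ using (P3), then sum over the $\alpha_i$, and bound the total by (P2). With $\Sigma$ the left side of \eqref{step3}, this gives
\[
\Sigma^t\exp\Big(\psi(N^2-t|R|)-t\beta\ell\big(C/k+CM\eta+o(1)\big)-O(N)\Big)\le e^{\psi N^2+o(N^2)}.
\]
Taking $t$-th roots and letting $N\to\infty$ proves \eqref{step3}.

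\emph{Step 4.} By \eqref{crofton}, \eqref{step2} and \eqref{step3}, the sum in the proposition is at most
\[
\exp\Big(\psi|B|+\beta\ell\big(1-\delta_1+C/M+C/k+CM\eta+o(1)\big)\Big).
\]
Choose the parameters in the stated order, and take $\delta=\delta_1/2$.
\end{proof}

\subsection{Polygons}\label{ssec:poly}

The \emph{holes} of a polygon or walk are the finite components of its set of vacant vertices. A hole $A$ is \emph{large} if $|\partial A|\ge K':=2K/\delta$. Any other hole has $|A|\le|\partial A|^2\le K'|\partial A|$. Let $\bar P$ be the polygon $P$ together with all its holes.

Suppose that $B$ is obtained from $\bar P$ by removing some large holes. Then $B$ is connected, $P$ gives a pattern in $\cP(B)$, and $b(P)=b_B^+(P)+|\partial B|$. Also $Kn(B)\le K+\frac\delta2|\partial B|$. Fix $B$ and sum over the polygons from which it can be obtained in this way. For liquid $x$, Proposition \ref{domain} gives
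\begin{equation}\label{peierls}
\sum_Pw(P)\le\exp\big(\beta K+\psi|B|-\tfrac\delta2\beta|\partial B|\big).
\end{equation}

Put $\xc=\sup\{x:\psi(x)=0\}$. There are at most $3N^22^n$ polygons of length $n$ in $\Lambda_N$, so $\psi(\frac12)=0$ by \eqref{polypressure}. Also $\psi(1)\ge h_0>0$. Hence $\xc\in[\frac12,1)$ and $\psi(\xc)=0$.

\begin{proposition}\label{coexist}
For large $\beta$ there is an equilibrium state at $\xc$ with $\rho=1-o(1)$. At $x=\xc$, the total weight of all polygons, counted up to translation, is finite.
\end{proposition}

\begin{proof}
We first show that if $x\in(\xc,1]$ is liquid, then \emph{every} equilibrium state at $x$ has $\rho=1-o(1)$.

Put $t=\psi(x)>0$. Let $w'$ and $\psi'$ be the weight and pressure with parameters $xe^{-t}$ and $\beta+tK'$. The holes that are not large contain at most $K'b(P)$ vertices in all. Therefore
\[
w'(P)\le w(P)\,e^{-t|\bar P|}\prod_{A\text{ large}}e^{t|A|}
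=w(P)\,e^{-t|\bar P|}\sum_{\mathcal A}\prod_{A\in\mathcal A}\big(e^{t|A|}-1\big),
\]
where $\mathcal A$ runs over sets of large holes of $P$. Apply \eqref{peierls} for each choice of $\bar P$ and $\mathcal A$. Since $t=\psi$, the factors $e^{\pm t|\bar P|}$ cancel, and
\[
\sum_{P\subset\Lambda_N}w'(P)\le e^{\beta K}\sum_{\bar P}e^{-\delta\beta|\partial\bar P|/2}\sum_{\mathcal A}\prod_{A\in\mathcal A}\big(1-e^{-t|A|}\big)e^{-\delta\beta|\partial A|/2}.
\]
At most $6^j$ contours of length $j$ pass through a given face, and $1-e^{-t|A|}\le t|\partial A|^2$. So the right side is at most $Ce^{\beta K}N^2\exp(o(1)\,tN^2)$. By \eqref{polypressure}, $\psi'\le o(1)\,t$.

On the other hand, any equilibrium state $\lambda$ at $x$ gives $\psi'\ge t-t\rho(\lambda)-tK'b(\lambda)$. Divide by $t$ and use \eqref{apriori} and $K'\le C\beta$. This gives $\rho(\lambda)=1-o(1)$, as claimed.

The densities of equilibrium states are subgradients of the convex function $\log x\mapsto\psi$, so they increase with $x$. By \eqref{apriori} and $h_0>0$, the point $x=1$ is liquid. By (P1), there is a smallest liquid point $x_*$ in $[\xc,1]$.

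Suppose $x_*>\xc$. A limit of equilibrium states at $x\uparrow x_*$ is an equilibrium state at $x_*$ with $\rho\le1-\eta$. This contradicts what we have just shown. So all of $[\xc,1]$ is liquid, and a limit as $x\downarrow\xc$ gives the required state. The last assertion follows by summing \eqref{peierls} over $B=\bar P$, with $\psi=0$.
\end{proof}

\subsection{Walks}\label{ssec:walks}

The ends of a walk may lie deep inside the globule. Joining them by an arbitrary path could cost more than the whole surface term. We use Lemma \ref{join} to remove them cheaply.

The \emph{span} of a walk is the largest number of parallel rows that it meets. A walk of span $L$ has diameter at most $CL$, and has at most $2L^2$ vertices.

\begin{proposition}\label{walks}
Let $\beta$ be large, $x=\xc$ and $L\ge L_0(\beta)$. The walks from the origin with span $L$ have total weight at most $e^{-\delta\beta L/4}$.
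\end{proposition}

\begin{proof}
We may assume that the span is attained by horizontal rows. Fix a small $\epsilon>0$. Choose $k\ge\max(5,1/\epsilon)$ afresh, and then $m$ so large that the constant $C_k$ of Lemma \ref{join} is at most $m$.

\emph{Choice of two lines.} Here $\psi_0=0$. The proof of \eqref{enta} applies to walks, with two exceptional tiles for the endpoints. It gives $\sum_\omega x^{|\omega|}e^{-\beta b(\omega)/24}\le e^{o(1)L^2}$ for $L\ge\beta$. So there is a positive $\tau=o(1)$ such that the walks with $\beta b(\omega)>\tau L^2$ have total weight at most $e^{-\tau L^2/2}$. These are negligible for large $L$.

For any other walk, the holes that are not large contain at most $K'b(\omega)=o(1)L^2$ vertices. By averaging, we can choose two horizontal lines that cross the walk, are at least $20$ rows apart, and are within $\epsilon L$ rows of the first and last endpoint respectively, such that their faces carry
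\begin{equation}\label{goodlines}
o(1)L/\beta\ \text{ boundary edges}\qquad\text{and}\qquad o(1)L\ \text{ vertices of holes that are not large.}
\end{equation}
Let $B$ consist of $\omega$ and its holes, omitting the large holes that touch a face of either line. All contours of $B$ have length at least $K'$, so $\ell(B)\le(1+\frac\delta2)|\partial B|$. We now fix the endpoints, the lines and $B$.

\emph{Removal of the ends.} Join each endpoint, by a fixed path of length at most $C\epsilon L$, to the midpoint of an edge crossing its line. Add these two paths $\gamma_1,\gamma_2$ to $\omega$ modulo $2$. All vertices now have even degree. Cut the plane along the two lines. Each of the three pieces is then described by a colouring of its faces, and we take the lowest piece to be $+$ far from the walk.

Move the pieces apart vertically, opening two gaps of $D$ rows. Give each new face the colour of a nearest face on the lower side of its gap. Colour all faces outside a very large box $+$.

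Divide the lines into segments of length $mk$. Call a segment \emph{active} if one of its faces has a vertex in $B$ or on $\gamma_1\cup\gamma_2$. Apply Lemma \ref{join} to the rectangle of the gap above each active segment.

There are at most $CL/(mk)$ active segments. By \eqref{goodlines}, all but $o(1)L$ of them avoid $\gamma_1\cup\gamma_2$ and have all the vertices of their faces on $\omega$. For such a segment the words on the two sides of the gap agree and there are no vacancies, so $\phi_j=0$ in every window. Hence at most $C\epsilon L$ boundary edges are created in and next to the rectangles.

Let $\cN$ consist of the faces of these rectangles and the faces along $\gamma_1$ and $\gamma_2$. Add a bounded number of faces, if necessary, to join components that are within distance $10$. At most $C\epsilon L$ faces of $\cN$ are untouched.

Every cycle touches $\cN$. Indeed, $\omega$ has no cycle, and any strand that runs along a gap or around the box leads to an active rectangle. By Lemma \ref{join}(iii) there are at most $C\epsilon L$ cycles. Every component of $\cN$ is touched by one of the pieces of $\omega$, and the parts of $\omega$ between visits to $\cN$ are intact. So $\cN$ ties the configuration, and Lemma \ref{merge} gives a polygon after $C\epsilon L$ flips.

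\emph{Comparison of weights.} Let $B'$ consist of the three displaced pieces of $B$, together with the rectangles above those segments that have a vertex of $B$ on one of their faces. It is connected. The polygon passes within a bounded distance of every displaced vertex of $\omega$ and every face of $\cN$. So its restriction $\zeta$ to $B'$ lies in $\cP(B')$. Strands along the inactive parts of the gaps lie outside $B'$ and carry no weight. Thus
\[
b_{B'}^+(\zeta)\le b(\omega)-|\partial B|+C\epsilon L,\qquad|\zeta|\le|\omega|+C_kL .
\]
Each $\zeta$ arises from at most $e^{C_kL}$ walks.

New boundary edges and new contours of $B'$ occur only at or next to segments whose faces carry an edge of $\partial B$. By \eqref{goodlines} there are $o(1)L/\beta$ such segments. Since $K\le C\beta$, we get $\ell(B')\le\ell(B)+o(1)L$. Proposition \ref{domain}, with $\psi=0$, now bounds the total weight of the walks with the given endpoints, lines and $B$ by
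\[
\exp\big(-\tfrac\delta2\beta|\partial B|+(C\epsilon+o(1))\beta L\big).
\]

Every contour of $B$ passes through one of $CL$ faces on the two lines. So there are at most $C^{L+j}$ sets $B$ with $|\partial B|=j$. Also $j\ge L$. The endpoints and lines can be chosen in polynomially many ways. Taking $\epsilon$ small compared with $\delta$, and then $\beta$ large, completes the proof.
\end{proof}

\subsection{The collapsed phase}\label{ssec:end}

\begin{proof}[Proof of Theorem \ref{strong}]
Take $x=\xc$ and put $Z_n=\sum_{\omega\in\Omega_n}w(\omega)$. Every walk in $\Omega_n$ has span at least $\sqrt{n/2}$. So Proposition \ref{walks} gives $Z_n\le e^{-\beta\sqrt n/C}$ for large $n$.

For a lower bound, let $\lambda$ be the rotation average of the state in Proposition \ref{coexist}. Let $\mathcal G$ be the set of patterns on $\Lambda_N$ that have no cycle and at least $N^2/2$ occupied vertices, so that $\lambda(\mathcal G)\ge\frac12$. Let $X$ and $X'$ be the total weights of $\mathcal G$ and of the other patterns without cycles. Split the entropy in (P3) according to $\mathcal G$. Since $\psi=0$,
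\[
-CN\le\log2+\lambda(\mathcal G)\log X+(1-\lambda(\mathcal G))\log X' .
\]
Closing patterns into polygons and using Proposition \ref{coexist} gives $X'\le e^{C\beta N}$ for large $N$. Hence $X\ge e^{-C\beta N}$.

Let $W_n$ be the total weight of the polygons of length $n$, up to translation. Closing the patterns in $\mathcal G$ shows that, for each large $N$, there is a length $n_N\in[N^2/3,2N^2]$ with $W_{n_N}\ge e^{-C\beta N}$.

We next use the usual concatenation of polygons. Place two polygons so that a rightmost vertical edge of one and a leftmost vertical edge of the other are opposite sides of a face, and flip that face. This gives $W_{n+n'+2}\ge e^{-C\beta}W_nW_{n'}$.

For large even $n$ take $N=\lfloor\sqrt n/2\rfloor$. Then $n/13\le n_N\le n/2$ and $W_n\ge e^{-C\beta\sqrt n}W_{n-n_N-2}$. Iterate until the length is bounded. The lengths decrease geometrically, and polygons exist for every even length from $10$ on. So $W_n\ge e^{-C\beta\sqrt n}$ for all large even $n$. Deleting an edge or a vertex from a polygon gives $Z_n\ge e^{-C\beta\sqrt n}$ for all large $n$.

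By \eqref{weights}, $c_n(u)=e^{\beta(n+3)}\xc^{-n-1}Z_n$. Hence $\kappa(u)=\beta-\log\xc$, and (i) follows.

Dividing the bound of Proposition \ref{walks} by the lower bound for $Z_n$ gives the tail estimate in (ii), and hence the upper bound for $\langle R_{\mathrm g}^2\rangle_n$. The lower bound holds for any $n+1$ distinct lattice vertices.

By \eqref{weights} and \eqref{polypressure}, the free energy in (iii) is $\psi(z\sqrt u)$. It vanishes exactly for $z\le\xc e^{-\beta}=e^{-\kappa(u)}$. Its right derivative in $\log z$ at that point is at least $\rho(\lambda)=1-o(1)$, which proves (iii).

Finally, $\psi_0(\xc)=0$ gives $-\log\xc\ge h_0$. Using $\lambda$ as a trial measure at $x=1$ gives $-\rho(\lambda)\log\xc\le\psi(1)=h_0+o(1)$. So $\kappa(u)-\beta\to h_0$.
\end{proof}

\section{Conclusion}\label{sec:conc}

The nearest-neighbour ISAW on the honeycomb lattice has a collapse transition, with $1.006\le\uc<\infty$. At low temperature it has size exponent $\nu=\frac12$ and the surface term of order $\sqrt n$ proposed in \cite{OPB}, and its dense phase coexists with the empty lattice.

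Several questions remain. We have not computed $u_0$, which our proof makes very large, and we have not shown that every $u>\uc$ is collapsed. The exponents at the $\theta$-point are untouched. Our bounds are consistent with the estimate $2.767\pm0.002$ of \cite{BGJ}, but they do not sharpen it numerically, and they do not decide whether $\uc=\sqrt{2+4\sqrt2}$.

\end{document}
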